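\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\1}{\mathbf{1}}

\title{Beyond the mean-field limit: the cube-root law of adaptation\\ for logistic branching diffusions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study branching Brownian particles with a position-dependent birth rate and logistic competition, when the carrying capacity $K$ tends to infinity and the noise amplitude $\sigma$ tends to zero. For $K^{-3/2+\alpha}\le\sigma\ll1/\log K$, we prove that the population concentrates at a single point. On the time scale $(\sigma^4\log(K\sigma^{2/3}))^{-1/3}$, this point solves $\dot\xi=6^{1/3}|g(\xi)|^{-2/3}g(\xi)$, where $g$ is the selection gradient. The result holds in every dimension for global competition, and for general competition kernels in dimension one. It identifies the macroscopic dynamics between the regime of the canonical equation of adaptive dynamics and that of the mean-field equation. It also proves, with its constant, the speed of adaptation predicted by the theory of noisy fitness waves. The main step is a maximum principle for the lead of the fittest individuals, in a limiting variational problem with an extinction threshold.
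\end{abstract}

\section{Introduction and main result}

Large population limits connect individual-based models to nonlinear evolution equations \cite{FM04,FM15}. Fontbona and Mu\~noz-Hern\'andez \cite{FMH} made this connection quantitative for binary branching diffusions with a global logistic death rate, and proposed position-dependent demographic rates as a next case to understand. Fluctuation results \cite{Ten} and weak error estimates \cite{CRT} for related models have followed. Such results concern fixed coefficients and a fixed time interval. In evolutionary applications, however, the position is a heritable trait and diffusion represents small mutations. The population then moves visibly only over times that diverge as the mutations become small. One wants to know whether the limiting equation still describes a large finite population over these times and, if it does not, which law replaces it.

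We answer this question for a wide range of joint scalings. The population is described by
\[
\mu^K_t=\frac1K\sum_{i=1}^{N_t}\delta_{X_i(t)},\qquad X_i(t)\in\RR^d,
\]
and evolves according to the following rules.
\begin{itemize}
\item Individuals move as independent Brownian motions with generator $\frac12\sigma^2\Delta$, where $\sigma=\sigma_K$.
\item An individual at $x$ produces one offspring at $x$ at rate $r(x)$.
\item An individual at $x$ dies at rate $\int c(x,y)\,\mu^K_t(\dd y)$.
\end{itemize}
A constant kernel $c$ gives the death mechanism of \cite{FMH}. A population concentrated at $x$ has equilibrium mass and selection gradient
\[
\bar n(x)=\frac{r(x)}{c(x,x)},\qquad g(x)=\nabla r(x)-\bar n(x)\,\nabla_1c(x,x),
\]
where $\nabla_1$ acts on the first variable.

\medskip\noindent\textbf{Hypothesis (H):}
\begin{enumerate}
\item[H.1.] The functions $r\in C^2_b(\RR^d)$ and $c\in C_b^2(\RR^{2d})$ are bounded below by positive constants.
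\item[H.2.] Either (a) $c(x,y)$ does not depend on $x$, so that $g=\nabla r$, or (b) $d=1$.
\item[H.3.] $\sigma_K\log K\to0$, and $\sigma_K\ge K^{-3/2+\alpha}$ for some $\alpha>0$.
\item[H.4.] The initial state is deterministic. All its individuals lie within distance $(\sigma_K\log K)^{2/3}$ of a point $x_0$ with $g(x_0)\ne0$, and $N_0/K\to\bar n(x_0)$.
\end{enumerate}

Set
\[
L=\log\bigl(K\sigma^{2/3}\bigr),\qquad T_K=(\sigma^4L)^{-1/3}.
\]
Let $\xi$ be the solution of
\begin{equation}\label{eq:ode}
\dot\xi=6^{1/3}\,\frac{g(\xi)}{|g(\xi)|^{2/3}},\qquad \xi(0)=x_0,
\end{equation}
up to the first time $t_*\in(0,\infty]$ at which it reaches a zero of $g$.

\begin{thm}\label{thm:main}
Assume \textnormal{(H)}. For every $T<t_*$, as $K\to\infty$,
\[
\sup_{t\le T}\Bigl(\max_i\bigl|X_i(T_Kt)-\xi(t)\bigr|+\bigl|\langle\mu^K_{T_Kt},1\rangle-\bar n(\xi(t))\bigr|\Bigr)\longrightarrow0\quad\text{in probability}.
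\]
In case \textnormal{(a)}, suppose that $t_*<\infty$ and that $\xi(t_*)$ is a strict local maximum of $r$. Then the convergence holds for every $T$, with $\xi(t)=\xi(t_*)$ for $t\ge t_*$.
\end{thm}

In the original time, the population thus moves along the selection gradient at speed $(6\sigma^4L|g|)^{1/3}$. In case (a) its fitness increases at rate
\begin{equation}\label{eq:physics}
\bigl(24D^2\log(KD^{1/3})\bigr)^{1/3}(1+o(1)),\qquad D=\tfrac12\sigma^2|\nabla r|^2 .
\end{equation}
This is the speed predicted for fitness waves driven by many small mutations. The prediction goes back to the cut-off theory of Tsimring, Levine and Kessler \cite{TLK}; for the formula see \cite{CKL,Hal,NH}. Rigorous results on the rate of adaptation are known for mutations of a fixed size \cite{YEC,Kel} and in regimes of rare mutations \cite{DM,Sch}. For diffusive mutation, Roberts and Schweinsberg \cite{RS} analysed a branching Brownian motion without interaction, in which the speed is a prescribed parameter. To our knowledge, \eqref{eq:physics} has not been proved before for a population that regulates its own size.

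Theorem \ref{thm:main} lies between the two standard macroscopic theories of trait evolution. The first is the canonical equation of adaptive dynamics \cite{DL}, in which the velocity is linear in $g$. It has been derived for rare mutations \cite{CM,BBC}, and for frequent mutations in a range of sizes below $K^{-3/2}$ \cite{CH}. The second starts from the mean-field equation
\begin{equation}\label{eq:mf}
\partial_t\mu_t=\frac{\sigma^2}2\Delta\mu_t+\Bigl(r-\int c(\cdot,y)\,\mu_t(\dd y)\Bigr)\mu_t
\end{equation}
and leads to a constrained Hamilton--Jacobi equation on the time scale $1/\sigma$ \cite{DJMP,PB}. See \cite{CMMT} for a derivation of Hamilton--Jacobi equations from branching processes without competition. Mean-field estimates of Gronwall type extend to times of order $\log K$, so they reach the scale $1/\sigma$ when $\sigma\log K\to\infty$. Under (H.3), equation \eqref{eq:mf} predicts the wrong time scale and, in general, the wrong final state, as the next statement shows.

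\begin{prop}\label{prop:mf}
In case \textnormal{(a)}, let $\mu_t$ solve \eqref{eq:mf} with $\mu_0=\bar n(x_0)\delta_{x_0}$. Under \textnormal{(H)}, for every $t>0$,
\[
\frac1{T_Kt}\int_0^{T_Kt}\frac{\langle\mu_s,r\rangle}{\langle\mu_s,1\rangle}\,\dd s\longrightarrow\sup_{\RR^d}r .
\]
\end{prop}

On the scale $T_K$, the mean-field solution therefore reaches the highest fitness at once. The finite population climbs at finite speed and stops at a local maximum. A failure of the large population limit to commute with a macroscopic limit was found for spatial invasions in \cite{MRT}.

The next section introduces the relevant scales and explains the proof.

\section{Preliminaries and strategy of the proof}\label{sec:prelim}

A bar over a quantity attached to individuals denotes its average over the living population. We write $n_t=N_t/K$, and ``with high probability'' means with probability tending to one as $K\to\infty$. The following routine lemma is proved in the Appendix, together with Proposition \ref{prop:mf}.

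\begin{lem}\label{lem:mass}
There are constants $0<n_-<n_+$ such that, with high probability, $n_t\in(n_-,n_+)$ for all $t\le K^3$. For each $\eta>0$ there is $\eta'>0$ such that, with high probability, $|n_t-\bar n(\bar X_t)|\le\eta$ for all $t\le K^3$ up to the first time at which the diameter of the population exceeds $\eta'$.
\end{lem}

Define a unit of length and a unit of time by
\[
\eps=(\sigma L)^{2/3},\qquad B=L/\eps .
\]
By (H.3), for large $K$,
\begin{equation}\label{eq:scales}
\tfrac23\alpha\log K\le L\le\log K,\qquad K^{-1}\le\eps\to0,\qquad K/B=L^{-1/3}e^L,\qquad T_K=B/\eps\le K^2 .
\end{equation}
\emph{From now on, except in the Appendix, time is measured in units of $B$.} Theorem \ref{thm:main} then concerns times up to $T/\eps$.

Fix $T$ as in the theorem. In case (a) let $I=\RR^d$ and $F=r$. In case (b) let $I$ be a compact interval on which $g\ne0$ and whose interior contains $\xi([0,T])$, and let $F$ be a primitive of $g$. In both cases $\nabla F=g$. Let $\vartheta$ be the minimum of $(T+1)/\eps$ and the first time at which an individual hits $\partial I$. Put
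\[
W_i=\frac{X_i}\eps,\qquad Y_i=\frac{F(X_i)}\eps,\qquad G_i=\frac1\eps\Bigl(r(X_i)-\int c(X_i,y)\,\mu^K(\dd y)\Bigr).
\]
Then $W_i$ is a Brownian motion with generator $\Delta/(2L)$, and individual $i$ has net growth rate $LG_i$. We call $Y_i$ its \emph{fitness} and $Y_i-\bar Y$ its \emph{lead}. At times before the birth of $i$, these symbols refer to its ancestor. The resulting trajectory is the \emph{line} of $i$.

For $R\ge1$, let $\tau_R$ be the minimum of $\vartheta$ and the first time at which
\[
n_t\notin(n_-,n_+),\quad\text{or}\quad\max_{i,k}|Y_i-Y_k|\ge R,\quad\text{or, in case (b) only,}\quad|n_t-\bar n(\bar X_t)|\ge\eta_K .
\]
In case (b) the diameter is $O(\eps)$ up to this time. By Lemma \ref{lem:mass}, we can therefore choose $\eta_K\to0$ so slowly that, with high probability, $\tau_R$ is caused by neither the first nor the third condition. Before $\tau_R$ we have, uniformly,
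\begin{equation}\label{eq:GY}
G_i-G_k=(1+o(1))(Y_i-Y_k),\qquad G_i-\bar G=Y_i-\bar Y+o(1).
\end{equation}
In case (a) these identities are exact. In case (b) they hold because the derivative of $r-\int c(\cdot,y)\mu^K(\dd y)$ equals $g+o(1)$ on the convex hull of the population, and $|g|$ is bounded below on $I$.

All the martingale estimates below come from one computation.

\begin{lem}\label{lem:price}
Suppose that each individual carries a label $f_i$, inherited at birth, with $\dd f_i=a_i\,\dd t+\beta_i\cdot\dd W_i$. Before $\tau_R$, the average $\bar f$ has drift
\[
\bar a+\frac LN\sum_if_i\,(G_i-\bar G)+O\Bigl(\frac BK\Bigr)\frac1N\sum_i|f_i-\bar f| .
\]
The predictable bracket of its local martingale part grows at rate at most
\[
\frac{CB}{K}\,\frac1N\sum_i(f_i-\bar f)^2+\frac1{LN^2}\sum_i|\beta_i|^2 .
\]
\end{lem}

\begin{proof}
A birth from $i$ changes $\bar f$ by $(f_i-\bar f)/(N+1)$, and the death of $i$ changes it by $-(f_i-\bar f)/(N-1)$. Both rates are $O(B)$ and their difference is $LG_i$. Replacing $N\pm1$ by $N$ produces the error term.
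\end{proof}

\subsection{Proof strategy and plan of the paper}

Over a bounded time interval, consider the individuals near a point $x_*$ with $\omega=|g(x_*)|>0$. After centring the fitness, the number of those with fitness near $y$ is about $Be^{Lu(t,y)}$, while $\bar Y_t$ is close to a function $m(t)$. A family that follows a fitness path $\gamma$ changes its exponent by
\[
A_\gamma(s,t)=\int_s^t\Bigl(\gamma-m-\frac{\dot\gamma^2}{2\omega^2}\Bigr),
\]
as long as this exponent stays positive. We shall show that the limits $(m,u)$ have the following properties.

\medskip\noindent\textbf{Condition (C):}
\begin{enumerate}
\item[C.1.] The function $m\colon\RR\to\RR$ is nondecreasing. For each $t\in\RR$, the function $u(t,\cdot)\colon\RR\to[-\infty,1]$ is upper semicontinuous and equals $-\infty$ outside $[m(t)-R,m(t)+R]$.
\item[C.2.] If $u(t,y)>-\infty$, there is $\gamma\in H^1_{\rm loc}((-\infty,t])$ with $\gamma(t)=y$ and
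\[u(t,y)\le u(s,\gamma(s))+A_\gamma(s,t)\quad\text{for all }s\le t.\]
\item[C.3.] If $\gamma\in H^1([s,t])$ and $u(s,\gamma(s))+A_\gamma(s,t')>0$ for all $t'\in[s,t]$, then
\[u(t,\gamma(t))\ge u(s,\gamma(s))+A_\gamma(s,t).\]
\item[C.4.] If $u(t,y)>-\infty$ and $y>m(t)$, then $y$ belongs to the closure of $\{u(t,\cdot)>0\}$.
\end{enumerate}
We call the pair \emph{saturated} if, for every $t$, the maximum of $u(t,\cdot)$ is $1$ and $m(t)$ lies in the convex hull of the maximizers. This will hold when the whole population is near $x_*$.

Path optimization under a survival constraint is familiar for branching processes without interaction \cite{BBHHR}. Population exponents cut off at zero appear in \cite{DM}, and survival thresholds were added to Hamilton--Jacobi models in \cite{PG,MBPS}. The difficulty here is that $m$ is unknown. It responds to the fittest individuals with a delay and then slows them down, so a larger initial profile need not stay larger. This feedback and the oscillations it generates are studied heuristically in \cite{Fis}. A delay of the same kind gives a renewal equation in the regime of \cite{Sch}. The central step of our proof is that every saturated pair has the same speed.

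\begin{prop}\label{prop:speed}
There is a universal constant $C$ such that every saturated pair satisfying \textnormal{(C)} obeys
\[
\bigl|m(t)-m(0)-6^{1/3}\omega^{4/3}t\bigr|\le C\omega^{2/3}\qquad\text{for all }t\ge0 .
\]
\end{prop}

Section \ref{sec:families} contains the estimates on the particle system, and Section \ref{sec:limit} deduces Condition (C) from them. Proposition \ref{prop:speed} is proved in Section \ref{sec:speed}, which is deterministic and can be read on its own. In Section \ref{sec:proof} we show that all lines follow the direction of $g$, and we conclude. Section \ref{sec:ext} discusses the cases left open.

\section{Families and a priori bounds}\label{sec:families}

In this section $s$ is a deterministic time and $E$ is a set of individuals alive at time $s$, chosen using the past. We write $i\succ E$ if the line of $i$ belongs to $E$ at time $s$. Let $Z_t$ be the number of such individuals alive at time $t$, and let $q_t=Z_t/N_t$. The probability bounds in Lemmas \ref{lem:upper}, \ref{lem:dicho} and \ref{lem:lower} hold conditionally on the past at time $s$, uniformly in $s$ and $E$.

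For a deterministic step function $p$ with values in $\RR^d$, set
\[
\cA_i^p(s,t)=\int_s^t\Bigl(Y_i-\bar Y+\frac{|p|^2}2\Bigr)-\int_s^tp\cdot\dd W_i .
\]

\begin{lem}\label{lem:upper}
Fix $R$, $j$ and $\eta>0$. For large $K$, uniformly in $p$, with probability at least $1-e^{-\eta L/2}$,
\[
\sum_{i\succ E}e^{-L\cA^p_i(s,t)}\le|E|\,e^{\eta L}\qquad\text{for all }t\in[s,(s+j)\wedge\tau_R].
\]
\end{lem}

\begin{proof}
Take $f_i=\1_{i\succ E}\,e^{-L\cA_i^p(s,t)}$. Its drift along a line is $-L(Y_i-\bar Y)f_i$. By Lemma \ref{lem:price} and \eqref{eq:GY}, the drift of $\bar f$ is at most $\kappa_K\bar f$ for a deterministic $\kappa_K=o(L)$. Hence $e^{-\kappa_K(t-s)}\bar f_t$, stopped at $\tau_R$, is a nonnegative supermartingale. Apply the maximal inequality and use $N_t/N_s\le C$.
\end{proof}

The next lemma says that a family with a positive lead either dies out or becomes large. It makes no assumption on the initial size of the family.

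\begin{lem}\label{lem:dicho}
For each $\kappa\ge1$ there is $b_\kappa>0$ with the following property. Fix $R$, $\theta>0$ and $h_0>0$. For large $K$ and all $h\in[h_0,1]$, the probability that
\begin{itemize}
\item $s+h\le\tau_R$,
\item all descendants of $E$ have lead in $[\the,\kappa\theta]$ throughout $[s,s+h]$, and
\item $0<Z_{s+h}<Be^{b_\kappa\theta Lh}$
\end{itemize}
is at most $e^{-b_\kappa\theta Lh}$. The constant $b_\kappa$ does not depend on $R$, $\theta$ or $h_0$.
\end{lem}

\begin{proof}
Take $s=0$, and stop the process at $\tau_R$ or when a lead leaves $[\theta,\kappa\theta]$. Put $\rho=\theta L$ and $\zeta=\rho(K/B)q$. This is a pure jump process, absorbed at $0$. Its jumps have size $O(\eps)$ and at most double its value. By Lemma \ref{lem:price} and \eqref{eq:GY}, its drift lies in $[\rho\zeta/2,2\kappa\rho\zeta]$ and its bracket rate is at most $C\rho\zeta$. When $\zeta\le1$, the births within the family alone give a bracket rate of at least $b\rho\zeta$, for a constant $b>0$.

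Write $\mathcal L$ for the drift of a function of $\zeta$. For $A$ large, depending only on $\kappa$, $b$ and $C$, Taylor's formula gives
\[
\mathcal L\sqrt\zeta\le-\frac{b'\rho}{\sqrt\zeta}\quad\text{for }0<\zeta\le\frac1A,
\qquad
\mathcal L\frac A{A+\zeta}\le-\frac{\rho A\zeta}{4(A+\zeta)^2}\quad\text{for }\zeta\ge0 .
\]
In the first inequality concavity dominates the drift. In the second, the drift dominates convexity. Let
\[
\varphi(\zeta)=\min\Bigl\{\sqrt{A\zeta},\frac A{A+\zeta}\Bigr\}.
\]
The first function attains the minimum only where $\zeta\le1/A$, and the second only where $\zeta\ge1/(4A)$. For a jump process, the drift of a minimum is at most that of the function attaining it. Therefore
\[
\mathcal L\varphi\le-b''\rho\,\psi,\qquad\varphi\le A\psi,\qquad\text{where }\psi(\zeta)=\frac{\1_{\zeta>0}}{1+\zeta}.
\]
With $b_1=b''/(2A)$, the process $e^{b_1\rho t}\varphi(\zeta_t)+\frac12b''\rho\int_0^te^{b_1\rho t'}\psi(\zeta_{t'})\,\dd t'$ is thus a supermartingale starting from at most $1$.

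Let $x=e^{b_1\rho h/2}$. If the process is not stopped before $h$ and $0<\zeta\le x$ on $[0,h]$, the integral term at time $h$ is at least a constant times $x$. This event has probability at most $C/x$. Once $\zeta$ has exceeded $x$, the supermartingale $A/(A+\zeta)$ shows that it returns below $\sqrt x$ with probability at most $C/\sqrt x$. Since $Z\ge n_-B\zeta/\rho$, the claim follows with $b_\kappa=b_1/5$.
\end{proof}

Let $\mathbb G=\lceil L\rceil^{-1}\ZZ$. We call its elements \emph{grid} values.

\begin{prop}\label{prop:apriori}
There are constants $R$ and $C$ such that, with high probability, $\tau_R=\vartheta$ and, for all $s\le t\le\vartheta$ with $t-s\le1$ and all individuals $i$ alive at time $t$,
\begin{equation}\label{eq:apriori}
\bar Y_t\ge\bar Y_s-2L^{-1/2},\qquad|W_i(t)-W_i(s)|\le C\sqrt{t-s+1/L}.
\end{equation}
\end{prop}

\begin{proof}
We fix a large constant $R_0$ and then a larger constant $R$, both specified below. The constants $C_0$ and $C_1$ will depend on neither. All statements are understood up to $\tau_R$, which is $O(K)$.

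\emph{Mean fitness.} Apply Lemma \ref{lem:price} with $f_i=Y_i$. The covariance of $Y$ and $G$ is nonnegative by \eqref{eq:GY}, so the drift of $\bar Y$ is at least $-C(\eps/L+B/K)$. Its jumps are $O(1/K)$ and its bracket rate is $O(B/K)$. For large $K$, the drift of $e^{-L^2\bar Y}$ is therefore at most $Le^{-L^2\bar Y}$. After any stopping time, $\bar Y$ then falls by $L^{-1/2}$ within two units of time with probability at most $e^{2L-L^{3/2}}$.

For each integer $k$ and each level in $L^{-1/2}\ZZ$, use this at the first time after $k$ at which $\bar Y$ is at or above that level. Since $|\bar Y|=O(K)$, the number of pairs is polynomial in $K$. A union bound gives the first inequality in \eqref{eq:apriori}.

\emph{Displacements.} Choose $C_0$ with $e^{C_0L/2}\ge K^{10}$. Apply Lemma \ref{lem:upper} with $\eta=C_0$ and $E$ the whole population. Do this at each grid time $s$, for $p=0$ and for the constant vectors $p$ of length $\sqrt{(1+R_0h)/h}$ along the coordinate axes, with $h\in\mathbb G\cap(0,2]$. With high probability, every line then satisfies
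\begin{equation}\label{eq:allines}
\cA_i^p(s,t)\ge-2C_0\qquad\text{for all these }s,p\text{ and all }t\in[s,s+2].
\end{equation}
Consequently, as long as all leads stay below $2R_0$,
\begin{equation}\label{eq:mod}
|W_i(t)-W_i(s)|\le C\sqrt{h(1+R_0h)}\qquad\text{for }t\in[s,s+h].
\end{equation}
In particular, over a unit interval with integer endpoints, $Y_i$ moves by at most $C_1\sqrt{R_0}$. We require $C_1\sqrt{R_0}+1\le R_0/8$, and we take $R_0$ larger than the initial spread of the $Y_i$.

\emph{The largest lead.} We show by induction that it is at most $R_0$ at integer times, and less than $2R_0$ in between. Suppose that it is at most $R_0$ at time $k$. Up to the first time in $[k,k+1]$ at which it reaches $2R_0$, the two previous steps bound it by $R_0+R_0/8$. So it does not reach $2R_0$.

Let $E$ consist of the individuals with lead at least $R_0/2$ at time $k$. Apply Lemma \ref{lem:dicho} with $\theta=R_0/8$, $\kappa=16$ and $h=1$, taking $R_0$ so large that $e^{b_{16}\theta L}\ge K^{10}$. The population size is less than $BK^{10}$. Hence, outside an event of probability $K^{-10}$, one of two things happens.
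\begin{itemize}
\item $E$ has no descendant at time $k+1$. The largest lead at that time is then at most $R_0/2+R_0/8$.
\item Some descendant has lead less than $R_0/8$ at a time $t\le k+1$. Then $\bar Y_t\ge\bar Y_k+R_0/4$, so the largest lead at time $k+1$ is at most $R_0+R_0/8-R_0/4$.
\end{itemize}
A union bound over $k$ completes the induction. Now \eqref{eq:mod} gives the second inequality in \eqref{eq:apriori}.

\emph{The smallest lead.} Let $i$ be alive at a time $t\in[k+1,k+2]$. By \eqref{eq:allines} with $p=0$, we have $\int_k^{k+1}(Y_i-\bar Y)\ge-2C_0$. Together with \eqref{eq:apriori}, this gives $Y_i(t)\ge\bar Y_k-C$. We also have $\bar Y_t\le\max_lY_l(t)\le\bar Y_k+C$. For $t\le1$, use (H.4) instead. The spread of the $Y_i$ is thus bounded, up to and including $\tau_R$, by a constant that depends on $R_0$ but not on $R$. Choosing $R$ larger than this constant gives $\tau_R=\vartheta$.
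\end{proof}

We fix this $R$. Let $\tau$ be the minimum of $\tau_R$ and the first time $t$ at which \eqref{eq:apriori} fails. Then $\tau=\vartheta$ with high probability. Our last estimate is a lower bound for large families.

\begin{lem}\label{lem:lower}
There is a constant $C_2$ with the following property. Fix $j$. For large $K$, let $h\in[1/j,1]$ and $|p|\le j$, and suppose that $|E|\ge Be^{C_2(1+|p|^2)Lh}$. Let $y_E=\min_{i\in E}Y_i(s)$. Outside an event of probability $e^{-Lh}$, if $s+h\le\tau$, then the number of individuals $i\succ E$ alive at time $s+h$ with $|W_i(s+h)-W_i(s)-ph|\le1/j$ is at least
\[
|E|\exp\Bigl(L\Bigl[\int_s^{s+h}(y_E-\bar Y)-\frac{|p|^2h}2-C_2h^{3/2}\Bigr]\Bigr).
\]
\end{lem}

\begin{proof}
Take $s=0$. Let $\chi\colon\RR^d\to[0,1]$ be smooth, supported in the ball of radius $1/j$ about $ph$, and equal to $1$ on the concentric ball of half that radius. Let $f(t,\cdot)=e^{(h-t)\Delta/(2L)}\chi$. Then $|\nabla f|\le Cj$ and, by the Cameron--Martin formula and symmetry, $f(0,0)\ge\frac12e^{-L|p|^2h/2}$.

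The labels $f_i=\1_{i\succ E}\,f(t,W_i(t)-W_i(0))$ have no drift. By \eqref{eq:apriori}, all descendants of $E$ satisfy $Y_i\ge y_E-C\sqrt h$ before $\tau\wedge h$. Put
\[
\Gamma_t=L\int_0^t\bigl(y_E-C'\sqrt h-\bar Y\bigr),\qquad C'=C+1 .
\]
Lemma \ref{lem:price} shows that $e^{-\Gamma}\bar f$, stopped at $\tau$, is a submartingale. Before $\tau\wedge h$ we have $|\Gamma|\le CLh$, and the bracket rate of $\bar f$ is at most $C(B/K)q$. The same lemma gives $\EE(q_t;\,t<\tau)\le q_0e^{CLh}$. The martingale part of $e^{-\Gamma}\bar f$ therefore has variance at most $(B/K)q_0e^{CLh}$.

By Chebyshev's inequality, this martingale falls below $-\bar f_0/2=-q_0f(0,0)/2$ with probability at most $(B/|E|)\,e^{CLh+L|p|^2h}$. Otherwise $\bar f_h\ge e^{\Gamma_h}\bar f_0/2$. The number to be estimated is at least $N_h\bar f_h$, so a large $C_2$ gives the result.
\end{proof}

\section{Verification of Condition (C)}\label{sec:limit}

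A \emph{box} at time $s$ is a set of individuals of the form
\[
\{i:\ |Y_i(s)-y|\le\rho,\ |X_i(s)-x|\le\rho'\},
\]
where $y$, the coordinates of $x$, and $\rho,\rho'\in(0,1]$ are grid values. Before $\tau$, the positions stay in a fixed bounded set and the spread of the $Y_i$ is at most $R$. The number of nonempty boxes at a given time is therefore bounded by a power of $L$.

An integer time $t_0\in[j,\tau-j]$ is \emph{$j$-good} if the following hold for all grid times $s<t$ in $[t_0-j,t_0+j]$ and all boxes $E$ at time $s$, with $h=t-s$.
\begin{enumerate}
\item[G.1.] The inequality of Lemma \ref{lem:upper} holds with $\eta=1/j$, for all $p$ with $|p|\le j$ that have at most $j$ steps, and whose values and discontinuities are on the grid.
\item[G.2.] If $h\in[1/j,1]$, the conclusion of Lemma \ref{lem:lower} holds for all grid vectors $|p|\le j$ for which $|E|$ satisfies the assumption of that lemma.
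\item[G.3.] If $h\in[1/j,1]$, the event in Lemma \ref{lem:dicho} does not occur for $\theta\in\{1,1/2,\dots,1/j\}$ and $\kappa=R/\theta$.
\end{enumerate}
For fixed $j$ there are polynomially many conditions in $L$, and each fails with a probability that is exponentially small in $L$. Thus
\begin{equation}\label{eq:good}
\sup_{t_0}\mathbb P\bigl(j\le t_0\le\tau-j\text{ and }t_0\text{ is not $j$-good}\bigr)\longrightarrow0 .
\end{equation}

The rest of this section is deterministic. Consider a sequence of realizations indexed by $j$, with parameters $K_j$ so large that $L\ge j$ and $\eps\le j^{-2}$, each having a $j$-good time $t_j$. Shift time by $t_j$, and subtract $\bar Y_{t_j}$ from all fitnesses. Fix a point $x_*$ with $\omega=|g(x_*)|>0$.

To define limits at all real times at once, we take them along a fixed nonprincipal ultrafilter on the indices $j$, and we represent a real time by the grid time just below it. Define
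\[
m(t)=\lim_j\bar Y_t,\qquad u(t,y)=\lim_{\rho\downarrow0}\,\lim_j\frac1L\log\frac{\#\{i:\ |Y_i(t)-y|\le\rho,\ |X_i(t)-x_*|\le\rho\}}B .
\]
We call $\lim_jL^{-1}\log(\#S/B)$ the \emph{exponent} of a sequence of sets $S$ of individuals. The exponent of a finite union is the largest of the exponents. By \eqref{eq:scales}, the whole population has exponent $1$, and a single individual has finite exponent.

\begin{prop}\label{prop:C}
The pair $(m,u)$ satisfies \textnormal{(C)}. If the whole population at time $-j$ lies within $o(1)$ of $x_*$, the pair is saturated.
\end{prop}

\begin{proof}
Property (C.1) follows from the definitions and Proposition \ref{prop:apriori}. The almost monotonicity in \eqref{eq:apriori} also gives $\int_s^t\bar Y\to\int_s^tm$. We shall use that, over a bounded time interval, a line within $\rho$ of $x_*$ satisfies
\begin{equation}\label{eq:lin}
Y_i(t)-Y_i(s)=g(x_*)\cdot(W_i(t)-W_i(s))+O(\rho+\eps).
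\end{equation}

\emph{Proof of \textnormal{(C.2)}.} By \eqref{eq:apriori}, the fitness paths are asymptotically confined to a set that is compact for locally uniform convergence. We claim that there is a continuous path $\gamma$ with $\gamma(t)=y$ and the following property: for every neighbourhood of $\gamma$ and every $\rho>0$, the individuals within $\rho$ of $x_*$ at time $t$ whose fitness path lies in this neighbourhood have exponent at least $u(t,y)$. Indeed, if no such path existed, a finite covering would contradict the definition of $u(t,y)$.

Let $\pi$ be a scalar step function on $[s,t]$. Apply (G.1) to grid approximations of $p=\pi g(x_*)/\omega^2$ and to boxes at time $s$ shrinking to $(\gamma(s),x_*)$. By \eqref{eq:lin},
\[
u(t,y)\le u(s,\gamma(s))+\int_s^t\Bigl(\gamma-m+\frac{\pi^2}{2\omega^2}\Bigr)-\frac1{\omega^2}\int_s^t\pi\,\dd\gamma .
\]
The left side is finite. Taking the infimum over $\pi$ shows that $\gamma\in H^1([s,t])$ and gives (C.2).

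\emph{Proof of \textnormal{(C.3)}.} Apply (G.2) to boxes shrinking to $(y,x_*)$, and use \eqref{eq:lin}. If $0<h<1$ and $u(s,y)>C_2(1+|p|^2)h$, we obtain
\[
u\bigl(s+h,\,y+h\,g(x_*)\cdot p\bigr)\ge u(s,y)+\int_s^{s+h}(y-m)-\frac{|p|^2h}2-C_2h^{3/2}.
\]
For a $C^1$ path $\gamma$, iterate this along a uniform partition of $[s,t]$, with each $p$ parallel to $g(x_*)$. The accumulated error is $O(\sqrt h)$. The strict positivity assumed in (C.3) therefore ensures that the size condition holds at every step when $h$ is small. Let $h\to0$. A general $\gamma$ can be approximated in $H^1$ by $C^1$ paths with the same endpoints.

\emph{Proof of \textnormal{(C.4)}.} Choose $\theta=1/k<(y-m(t))/2$ with $k$ an integer, and let $h$ be small. In the limit, fitness moves along a line by at most $C\sqrt h$ during $[t-h,t]$. Take a box $E$ at time $t-h$ centred near $(y,x_*)$, with radii $2C\sqrt h$ and $\rho'$. It has descendants at time $t$, because $u(t,y)>-\infty$. All its descendants keep their fitness within $4C\sqrt h$ of $y$, while $\bar Y\le m(t)+o(1)$. Their leads are thus at least $\theta$. By (G.3), they have exponent at least $b_\kappa\theta h$ at time $t$. This bound does not depend on $\rho'$. By compactness, $u(t,y')\ge b_\kappa\theta h$ for some $y'$ with $|y'-y|\le4C\sqrt h$. Let $h\to0$.

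\emph{Saturation.} Under the extra assumption, the population lies within $o(1)$ of $x_*$ at each fixed time, since $j\eps\to0$. Hence $\max u(t,\cdot)=1$. The individuals whose fitness is at a fixed positive distance from the maximizers have exponent less than $1$. They form a vanishing fraction of the population, so $m(t)$ lies in the convex hull of the maximizers.
\end{proof}

\section{The speed of the limiting problem}\label{sec:speed}

\begin{proof}[Proof of Proposition \ref{prop:speed}]
Measuring time in units of $\omega^{-2/3}$ and fitness in units of $\omega^{2/3}$ reduces the claim to $\omega=1$. Let $v=6^{1/3}$. Define the edge of the population, its lead, and a maximal velocity by
\[
z(t)=\sup\{y:u(t,y)>0\},\qquad\ell(t)=z(t)-m(t)\in[0,R],\qquad M=\sup_{t\in\RR}\sqrt{2\ell(t)} .
\]
By (C.4), $u(t,y)=-\infty$ for $y>z(t)$. In particular, every path given by (C.2) satisfies $\gamma\le z$.

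\medskip\emph{Step 1: the last arc of an ancestral path.}
Let $u(t,y)>0$, take $\gamma$ from (C.2), and put
\[
S(s)=u(t,y)-A_\gamma(s,t)\le u(s,\gamma(s))\le1 .
\]
Suppose that $S>0$ on $[s,t]$. Then (C.3) applies to every path $\tilde\gamma$ that starts from $\gamma(s)$ and is close to $\gamma$ in $H^1$. It gives
\[
u(t,\tilde\gamma(t))\ge u(t,y)+A_{\tilde\gamma}(s,t)-A_\gamma(s,t).
\]
Variations with fixed endpoint show that $\ddot\gamma=-1$ on $[s,t]$. Variations of the endpoint then give
\begin{equation}\label{eq:slope}
u(t,y+e)\ge u(t,y)-\dot\gamma(t)\,e-O(e^2)\qquad\text{as }e\to0 .
\end{equation}
The function $S$ cannot be positive on all of $(-\infty,t]$. If it were, $\dot S\le R-\dot\gamma^2/2$ would tend to $-\infty$ as $s\to-\infty$, contradicting $S\le1$. So there is $a>0$ with $S(t-a)=0$ and $S>0$ on $(t-a,t]$. The right derivative of $S$ at $t-a$ is nonnegative and $m$ is nondecreasing. Hence, with right derivatives at $t-a$,
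\begin{equation}\label{eq:vel}
\tfrac12\dot\gamma(t-a)^2\le\gamma(t-a)-m(t-a)\le\tfrac12M^2,\qquad\dot\gamma(t)=\dot\gamma(t-a)-a\le M-a .
\end{equation}

\emph{Step 2: upper bounds at the edge.}
By \eqref{eq:slope} and \eqref{eq:vel}, the maximum of $y\mapsto u(t,y)+My$ cannot be attained where $u>0$. Therefore
\begin{equation}\label{eq:cone}
u(t,y)\le M(z(t)-y)\qquad\text{for }y\le z(t).
\end{equation}
Some maximizer of $u(t,\cdot)$ is at least $m(t)$, so $M>0$ and $\ell\ge1/M$.

Let $s<t$ and $u(t,y)>0$. Combine (C.2), \eqref{eq:cone} and the inequality $-\dot\gamma^2/2\le M^2/2-M\dot\gamma$ to get
\[
0<u(t,y)\le M(z(s)-y)+\int_s^t\bigl(\gamma-m+\tfrac12M^2\bigr).
\]
Since $\gamma-m\le\ell\le M^2/2$, the function $z(t)-Mt$ is nonincreasing. In particular $\ell$ is measurable, and
\begin{equation}\label{eq:edge}
z(t)-z(s)\le M(t-s)-\frac1M\int_s^t\bigl(\tfrac12M^2-\ell\bigr).
\end{equation}

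\emph{Step 3: a lower bound at the edge.}
For $0<h<M^{-2}$ we have $z(s)-m(s+h)\ge\ell(s+h)-Mh>0$. Take $p\ge0$ with $p^2/2<z(s)-m(s+h)$. Start from a point close to $z(s)$ at which $u(s,\cdot)>0$, and move at constant velocity $p$. The integrand of the action is positive during $[s,s+h]$, so (C.3) gives $z(s+h)\ge z(s)+ph$. Thus $z$ is nondecreasing and Lipschitz, and
\begin{equation}\label{eq:zdot}
\lambda:=\sqrt{2\ell}\le\dot z\le M\qquad\text{almost everywhere}.
\end{equation}

\emph{Step 4: the maximum principle, $M\le v$.}
Fix $t$ and a maximizer $y\le m(t)$ of $u(t,\cdot)$, and take $\gamma$ and $a$ from Step 1. By \eqref{eq:slope}, $\dot\gamma(t)=0$. Hence $a\le M$ and $y=\gamma(t-a)+a^2/2$.

The arc starts at the edge, that is, $\gamma(t-a)=z(t-a)$. Otherwise we could translate it to the right so that it starts at a point where $u(t-a,\cdot)>0$. Translation increases the action, and (C.3) would produce a value of $u(t,\cdot)$ larger than $1$.

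Let $\Xi=\int_{t-a}^t(M^2/2-\ell)\ge0$. Since $\ell(t)\le z(t)-y=z(t)-z(t-a)-a^2/2$, inequality \eqref{eq:edge} gives
\begin{equation}\label{eq:maxpr}
\tfrac12M^2-\ell(t)\ge\tfrac12(M-a)^2+\frac\Xi M .
\end{equation}
On the other hand, the action of the arc equals $S(t)-S(t-a)=1$. Computing it, and using $m=z-\ell$ and $\dot z\le M$, we find
\[
1=a\,z(t-a)+\frac{a^3}6-\int_{t-a}^tm\ \ge\ \frac{a^3}6-\frac{Ma^2}2+\frac{M^2a}2-\Xi=\frac{M^3-(M-a)^3}6-\Xi .
\]
Choose times $t$ along which $\ell(t)\to M^2/2$. By \eqref{eq:maxpr}, $a\to M$ and $\Xi\to0$. Hence $M^3\le6$.

\medskip\emph{Step 5: the edge attains the speed $v$.}
Take a maximizer of $u(t,\cdot)$ and its path $\gamma$ from (C.2), now on the interval $[t-v,t]$. Integration by parts and $(t-s)\dot\gamma-\dot\gamma^2/2\le(t-s)^2/2$ give
\[
\int_{t-v}^t\Bigl(\gamma-\frac{\dot\gamma^2}2\Bigr)\le v\,\gamma(t-v)+\frac{v^3}6=v\,\gamma(t-v)+1 .
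\]
By \eqref{eq:cone} and Step 4, $u(t-v,\gamma(t-v))\le v\,(z(t-v)-\gamma(t-v))$. Inserting both bounds in (C.2) yields $\int_{t-v}^tm\le v\,z(t-v)$. With \eqref{eq:zdot}, this implies
\[
\frac12\int_{t-v}^t\lambda^2\ \ge\ \int_{t-v}^t\bigl(z(s)-z(t-v)\bigr)\,\dd s\ \ge\ \int_{t-v}^t(t-s)\,\lambda(s)\,\dd s .
\]
Integrate over $t\in[0,t_1]$. Since $0\le\lambda\le v$, the boundary terms are bounded by a universal constant, and we obtain
\[
\int_0^{t_1}\lambda\,(v-\lambda)\le C .
\]
By Step 2, $\lambda\ge\sqrt{2/v}$, so $\int_0^{t_1}(v-\lambda)\le C$. Now \eqref{eq:zdot} gives $vt_1-C\le z(t_1)-z(0)\le vt_1$. Finally, $0\le z-m\le v^2/2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We first transfer the information on the limiting problem to the particle system. For $g(x)\ne0$, let $\Pi_x$ be the orthogonal projection onto $g(x)^\perp$.

\begin{prop}\label{prop:local}
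There is a constant $C$ with the following property. For every integer $T_1\ge1$ and every $\omega_0>0$ there is $j\ge T_1$ such that, for large $K$, every $j$-good time $t_0$ satisfies:
\begin{enumerate}
\item[\textnormal{(i)}] If $i$ is alive at time $t_0+T_1$ and $x=X_i(t_0)$ has $|g(x)|\ge\omega_0$, then
\[\bigl|\Pi_x\bigl(W_i(t_0+T_1)-W_i(t_0)\bigr)\bigr|\le C\sqrt{T_1}.\]
\item[\textnormal{(ii)}] If the population at time $t_0-j$ lies within $1/j$ of a point $x$ with $|g(x)|\ge\omega_0$, then
\[\bigl|\bar Y_{t_0+T_1}-\bar Y_{t_0}-6^{1/3}|g(x)|^{4/3}T_1\bigr|\le C .\]
\end{enumerate}
\end{prop}

\begin{proof}
If one of the statements failed for every $j$ and for arbitrarily large $K$, we would obtain a sequence as in Section \ref{sec:limit}. Let $x_*$ be the limit of the corresponding points $x$. For (ii), Propositions \ref{prop:C} and \ref{prop:speed} give a contradiction when $C$ is large, since $g$ is bounded.

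For (i), let $(\gamma,w)$ be the limit of $(Y_i,W_i-W_i(0))$ along the offending lines. Then $u(t,\gamma(t))>-\infty$ on $[0,T_1]$, and $\gamma=\gamma(0)+g(x_*)\cdot w$. A box contains at most $e^{C_0L}$ individuals, so (G.1) gives $\lim_j\cA_i^p(0,T_1)\ge-C_0$ for every step function $p$. Optimizing over $p$ shows that $w\in H^1$ and $\int_0^{T_1}(\gamma-m-|\dot w|^2/2)\ge-C_0$. Equivalently,
\[
\frac12\int_0^{T_1}|\Pi_{x_*}\dot w|^2\le C_0+A_\gamma(0,T_1).
\]
By the Cauchy--Schwarz inequality, it suffices to show that $A_\gamma(0,T_1)\le2$.

Suppose that $A_\gamma(0,T_1)>2$. Put $\theta=1/T_1$, and let $s$ minimize $A_\gamma(0,t)-\theta t$ over $[0,T_1]$. Then $s<T_1$ and
\[
A_\gamma(s,t)\ge\theta(t-s)\quad\text{for }t\in[s,T_1],\qquad A_\gamma(s,T_1)>1+\theta(T_1-s).
\]
Letting $t\downarrow s$ gives $\gamma(s)\ge m(s)+\theta$. By (C.4), there is $y>\gamma(s)-\theta$ with $u(s,y)>0$. The translate of $\gamma$ that starts from $y$ at time $s$ has action at least $A_\gamma(s,t)-\theta(t-s)\ge0$ on each interval $[s,t]$. By (C.3), $u(T_1,\cdot)$ takes a value larger than $1$, which is impossible.
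\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Realize all the processes on one probability space. By Proposition \ref{prop:apriori} and \eqref{eq:good}, every sequence of values of $K$ has a subsequence along which, almost surely, the following hold:
\begin{itemize}
\item $\tau=\vartheta$ for large $K$;
\item for each $j$, the number of integers in $[j,\tau-j]$ that are not $j$-good is $o(1/\eps)$.
\end{itemize}
We fix such a realization and argue deterministically.

By \eqref{eq:apriori}, the rescaled lines $t\mapsto X_i(t/\eps)$ are Lipschitz with a common constant, up to a uniform error $o(1)$. The same holds for $\eps\bar Y_{t/\eps}$, which differs from $F(X_i(t/\eps))$ by at most $R\eps$ for every living $i$. Along a further subsequence, $\eps\vartheta\to t_I$ and $\eps\bar Y_{t/\eps}$ converges uniformly to a Lipschitz function $\Phi$ on $[0,t_I]$. The function $\Phi$ is nondecreasing by \eqref{eq:apriori}. Any limit point $x(\cdot)$ of rescaled lines is Lipschitz and satisfies
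\begin{equation}\label{eq:level}
x(0)=x_0,\qquad F(x(t))=\Phi(t).
\end{equation}

\emph{Direction.} Let $[t_1,t_2]$ be an interval on which $|g(x(t))|\ge2\omega_0$. Divide $[t_1/\eps,t_2/\eps]$ into consecutive windows of length $T_1$ with integer endpoints, and sum the bounds of Proposition \ref{prop:local}(i). The windows that are not $j$-good contribute $o(1)$, because the displacement of $W_i$ over each of them is bounded. We obtain
\[
\Bigl|\int_{t_1}^{t_2}\Pi_{x(t)}\,\dot x(t)\,\dd t\Bigr|\le\frac{C(t_2-t_1)}{\sqrt{T_1}} .
\]
Since $T_1$ is arbitrary, $\dot x$ is parallel to $g(x)$ almost everywhere on $\{g(x)\ne0\}$. Together with \eqref{eq:level}, this gives
\begin{equation}\label{eq:dir}
\dot x=\dot\Phi\,\frac{g(x)}{|g(x)|^2}.
\end{equation}
This equation has a unique solution up to the first zero of $g(x)$. All limit lines therefore coincide up to that time. Hence, until then, the whole population concentrates uniformly at the single point $x(t)$.

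\emph{Speed.} We can now apply Proposition \ref{prop:local}(ii) on compact intervals that precede the first zero of $g(x)$. Summing over windows and letting $T_1\to\infty$ gives $\dot\Phi=6^{1/3}|g(x)|^{4/3}$. With \eqref{eq:dir}, this is equation \eqref{eq:ode}. Thus every limit line agrees with $\xi$ up to time $t_*\wedge t_I$.

In case (b), $t_I\le T$ would mean that a limit line reaches $\partial I$ by time $T$. This contradicts the choice of $I$, so $t_I>T$. In case (a), $t_I=T+1$. If $\xi(t_*)$ is a strict local maximum of $r$, then a limit line cannot leave it, because the line is continuous and $r(x(t))=\Phi(t)$ is nondecreasing.

This proves the uniform convergence of the positions in probability. The convergence of the mass follows from Lemma \ref{lem:mass}.
\end{proof}

\section{Extensions}\label{sec:ext}

We close with three cases that our proof does not cover.

\begin{itemize}
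\item Hypothesis (H.3) makes $L$ comparable to $\log K$. We use this to obtain Proposition \ref{prop:apriori} simultaneously on all time windows. We expect Theorem \ref{thm:main} to hold whenever $L\to\infty$ and $\sigma\log K\to0$, that is, for all $K^{-3/2}\ll\sigma\ll1/\log K$. A proof along the present lines would need moment bounds on the spread of the fitness.

\item When $\sigma\log K$ tends to a positive constant, the unit $\eps$ is of order one and the fitness can no longer be linearized. The natural limit is an analogue of (C) on the whole trait space. Its uniqueness is not clear, because a fitness valley may be crossed with exponent exactly zero.

\item For general competition kernels in dimension $d\ge2$, relation \eqref{eq:GY} can fail. Individuals with the same fitness may be separated transversally and then feel different competition. Treating this case appears to require a bound on the age of the most recent common ancestor of the population.
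\end{itemize}

\section*{Appendix}

Here time is measured in its original units.

\begin{proof}[Proof of Lemma \ref{lem:mass}]
Let $H$ be a semimartingale with $H_0\le0$ and bounded drift. Suppose that it has jumps of size $O(1/K)$ at total rate $O(K)$, and a continuous martingale part with bracket rate $O(1/K)$. Suppose also that its drift is at most $-b<0$ whenever $H\ge0$. For small $\theta>0$, the drift of $e^{\theta KH}$ is nonpositive when $H\ge0$, and it is at most $CK$ otherwise. So $H$ reaches a given level $\eta>0$ before time $K^3$ with probability at most $CK^4e^{-\theta K\eta}$.

The drift of $n$ lies between $n(\inf r-n\sup c)$ and $n(\sup r-n\inf c)$. Take $n_+$ large and $n_-$ small, and stop the process when $n$ leaves $(n_-,n_+)$. The preceding bound, applied to $H=n-n_++1$ and to $H=2n_--n$, proves the first claim.

While the diameter is at most $\eta'\le1$, the process $\bar X$ has drift $O(\eta')$, jumps $O(1/K)$ and continuous bracket rate $O(1/K)$. Thus $n-\bar n(\bar X)$ has drift
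\[
-n\,c(\bar X,\bar X)\bigl(n-\bar n(\bar X)\bigr)+O(\eta'+1/K).
\]
Choose $\eta'$ small compared with $\eta$, and apply the bound to $H=\pm(n-\bar n(\bar X))-\eta/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:mf}]
In case (a), $\mu_s$ is a scalar multiple of the solution of the linear equation obtained by deleting the competition term. By the Feynman--Kac formula, with $\mathsf B$ a standard Brownian motion and $t'=T_Kt$,
\[
\int_0^{t'}\frac{\langle\mu_s,r\rangle}{\langle\mu_s,1\rangle}\,\dd s=\log\EE\exp\int_0^{t'}r(x_0+\sigma\mathsf B_s)\,\dd s .
\]
Fix $x_1$ and $\rho>0$. Consider the path that goes linearly from $x_0$ to $x_1$ in time $1/\sigma$ and then stays there. By the Cameron--Martin formula and the small ball estimate, $x_0+\sigma\mathsf B$ stays within $\rho$ of this path up to time $t'$ with probability at least $\exp(-C(1/\sigma+\sigma^2t'))$. Here $C$ depends on $x_1$ and $\rho$. Since $\sigma T_K=(\sigma L)^{-1/3}\to\infty$, the exponent is $o(t')$. The lower limit of the time average is therefore at least $\inf_{|x-x_1|\le\rho}r(x)$. Optimize over $x_1$ and $\rho$.
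\end{proof}

\end{document}
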